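\documentclass[12pt,a4paper]{scrartcl}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\GI}{\mathsf{GI}}
\newcommand{\FPT}{\mathsf{FPT}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}

\title{A Dichotomy for Graph Isomorphism on Classes with Finitely Many
Forbidden Induced Subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Elimination distance measures how far a graph is from a class that is regarded
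as trivial. Bulian and Dawar showed that graph canonisation is $\FPT$
parameterized by elimination distance to bounded degree, and asked which other
classes can serve as the trivial one. We answer this for every class $\cC$
defined by finitely many forbidden induced subgraphs. Either isomorphism of
graphs in $\cC$ is as hard as general graph isomorphism, or graphs in $\cC$ can
be canonised in polynomial time. In the second case canonisation is $\FPT$
parameterized by elimination distance to $\cC$, and even by $\cC$-treewidth.
To our knowledge, the dichotomy was open already for two forbidden induced
subgraphs.
\end{abstract}

\section{Introduction}

The \emph{graph isomorphism problem} ($\GI$) asks whether two given graphs are
isomorphic. Babai~\cite{Babai} solved it in quasipolynomial time, and a recent
preprint~\cite{HJ} reports the bound $n^{O(\log n)}$, but no polynomial-time
algorithm is known. Much work has therefore gone into restricted inputs. The
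problem is tractable for graphs of bounded degree~\cite{Luks,BL}, for graphs
excluding a topological minor~\cite{GM} and for graphs of bounded rank
width~\cite{GS}. It is $\FPT$ parameterized by treewidth~\cite{LPPS17} and by
the size of an excluded minor~\cite{LPPS22}. Bulian and Dawar~\cite{BD}
introduced \emph{elimination distance}, the number of rounds needed to reach a
trivial class when each round deletes one vertex from every component. They
proved that canonisation is $\FPT$ for this parameter when the trivial graphs
are those of degree at most $d$, and asked about other trivial classes.

We answer their question for all \emph{finitely defined} classes, that is,
classes given by a finite list of forbidden induced subgraphs. The graphs of
degree at most $d$ form one such class. Our main result is that every finitely
defined class $\cC$ satisfies one of the following.
\begin{itemize}
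\item Isomorphism of graphs in $\cC$ is $\GI$-complete.
\item Coloured graphs in $\cC$ can be canonised in polynomial time, and
  canonisation of arbitrary graphs is $\FPT$ parameterized by elimination
  distance to $\cC$.
\end{itemize}
The first alternative holds if $\cC$ contains an explicit family of subdivided
graphs, which we call a \emph{template}. The second holds if it does not.

The substance of the result lies at distance zero, where it completes a long
line of partial classifications. With one forbidden induced subgraph $F$,
isomorphism is tractable if $F$ is an induced subgraph of the four-vertex path,
and $\GI$-complete otherwise~\cite{BC}. The case of two forbidden induced
subgraphs was taken up by Kratsch and Schweitzer~\cite{KS17}.
Schweitzer~\cite{Schweitzer}, working towards a dichotomy for hereditary
classes, settled all but finitely many pairs, and Bonamy et al.~\cite{Bonamy}
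left six. Otachi and Schweitzer~\cite{OS} proved a dichotomy for finitely many
forbidden subgraphs that need not be induced. They also showed that infinite
lists can give intermediate complexity, so some finiteness assumption is needed.
The classifications for induced subgraphs proceed by structural analysis of
individual classes. We give one algorithm that works for every finitely defined
class without a template. Our theorem covers the six remaining pairs, although
we do not determine on which side each of them falls.

The algorithm first refines a partition of the vertices until the edge density
between any two classes is close to $0$ or $1$. Intermediate densities are
removed by means of eigenspaces of bounded dimension. Complementing the dense
pairs then leaves a graph of low density, the \emph{residue}. If the residue is
disconnected, we recurse on its components. The key step concerns a connected
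residue. We show that individualising \emph{any} vertex and refining again
reveals one and the same proper refinement of the partition. If it did not, we
would find two large induced fans facing each other along an induced path.
Membership in $\cC$ is decided by subgraphs of bounded size, so this single
configuration would force $\cC$ to contain a whole template.

Several ingredients come from earlier work. Splitting small colour classes, and
seeking an invariant set that one individualised vertex controls, are central
in the algorithms of Grohe, Neuen and Wiebking~\cite{GNW} and
Neuen~\cite{Neuen22,Neuen24}. Eigenspaces were used for isomorphism by Babai,
Grigoryev and Mount~\cite{BGM}, and components of partially complemented graphs
by Grohe and Neuen~\cite{GN}. Our partitions resemble those of Malliaris and
Shelah~\cite{MS}. Templates are close to the path encodings of
Schweitzer~\cite{Schweitzer} and to the flipped crossings of Dreier,
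M\"ahlmann and Toru\'nczyk~\cite{DMT}. Kratsch and Schweitzer~\cite{KS10}
treated deletion distance to tractable finitely defined classes. For
elimination distance we follow Bulian and Dawar in constructing a canonical
torso.

Section~\ref{S:prelim} fixes notation and Section~\ref{S:groups} collects the
group-theoretic tools. Section~\ref{S:templates} introduces templates and
proves hardness. Section~\ref{S:resolved} constructs the partitions, and
Section~\ref{S:residue} proves the key structural theorem. The dichotomy is
established in Section~\ref{S:canon} and extended to elimination distance in
Section~\ref{S:elim}.

\section{Preliminaries}
\label{S:prelim}

Graphs are finite, simple and undirected. We write $G[U]$ for the subgraph
induced by $U$, and $N(U)$ for the set of vertices outside $U$ with a neighbour
in $U$. Two vertices \emph{touch} if they are equal or adjacent. Isomorphisms
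of vertex-coloured graphs preserve colours, and a coloured graph belongs to a
class if its underlying graph does. A \emph{canonical form} assigns to each
graph an isomorphic graph, the same one to isomorphic inputs. A construction is
\emph{invariant} if it commutes with isomorphisms of its input. We use
$\GI$-completeness with respect to polynomial-time many-one reductions. A
problem is $\FPT$ with parameter $k$ if it is solvable in time $f(k)n^{O(1)}$
for a computable $f$. We put $[N]=\{1,\dots,N\}$.

The \emph{density} $\theta(A,B)$ of two non-empty vertex sets is the fraction
of pairs in $A\times B$ that are adjacent. We allow $A=B$. A partition of the
vertices is \emph{equitable} if, for all classes $A$ and $B$, every vertex of
$A$ has exactly $\theta(A,B)|B|$ neighbours in $B$. The \emph{type} of a walk
is the sequence of the classes of its vertices. To \emph{flip} a pair of
classes $A,B$ is to reverse the adjacency of all pairs of distinct vertices
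$a\in A$, $b\in B$.

Fix $r\ge3$. The $r$-dimensional Weisfeiler--Leman algorithm colours the
$r$-tuples of a graph $G$ with a vertex partition $\cP$. The first colour of a
tuple records the classes of its entries and their equalities and adjacencies.
In each round the colour of a tuple is extended by the multiset, over all
vertices $y$, of the $r$ colours obtained by substituting $y$ for one entry.
When this stabilises, we colour shorter tuples by repeating their last entry.
We call $\cP$ \emph{stable} if the final colouring of single vertices splits no
class of $\cP$. The partition into final vertex colours is always stable.

Let $\cP$ be stable and let $H$ arise from $G$ by flipping some pairs of
classes. The following are standard consequences of stability
(see~\cite{CFI}).
\begin{enumerate}
\item[(W1)] The partition $\cP$ is equitable in $H$. Take a graph with at most
  $r$ vertices, each assigned a class, and choose uniformly among its induced
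  embeddings into $H$ that respect the classes, assuming there is one. Then
  the image of each vertex is uniform in its class.
\item[(W2)] The distance from $x$ to $y$ in $H$, and the number of walks of a
  given type from $x$ to $y$, depend only on the colour of $(x,y)$. Each colour
  of pairs is a biregular relation between two classes.
\item[(W3)] Let $R$ be a non-empty union of colours of pairs, all joined by
  walks of one given type. Choose a pair in $R$ uniformly, and then a walk of
  this type between its ends uniformly. Then every vertex of the walk is
  uniform in its class.
\end{enumerate}
For (W3), note that the probability of seeing $z$ in a given position is a sum
over $(x,y)$ of a function of the colours of $(x,z)$, $(z,y)$ and $(x,y)$. Such
a sum depends only on the class of $z$.

\section{Canonisation relative to a group}
\label{S:groups}

This section gathers what we need about permutation groups. They are given by
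generators, and we freely use the basic polynomial-time
algorithms~\cite{Seress}. Let $\Gamma_d$ be the class of finite groups whose
non-abelian composition factors have order at most $d$. It is closed under
subgroups, quotients and extensions. To \emph{canonise} $x$ under a group
$\Delta$ is to find a member of the orbit of $x$ that depends only on $\Delta$
and the orbit, together with the coset of all elements that map $x$ to it.

\begin{theorem}[\cite{BCP,BL}]\label{T:BL}
For every $d$ there is a $c$ such that primitive groups of degree $m$ in
$\Gamma_d$ have order at most $m^c$. Strings indexed by an ordered set can be
canonised in polynomial time under any $\Gamma_d$-group acting on that set.
\end{theorem}

A \emph{labelling} of a set $B$ is a bijection from $B$ to $[|B|]$. A
\emph{labelling coset} is a set $\Delta\lambda$, where $\lambda$ is a labelling
and $\Delta$, the \emph{group} of the coset, permutes $[|B|]$. An
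\emph{object} over $B$ is a pair $(\tau,\Theta)$ of a string and a labelling
coset. Its \emph{image} under a labelling $\mu$ is $(\tau,\Theta\mu^{-1})$.
Images have unique encodings, computable in polynomial time, and we order them
by these encodings.

A function from $B$ to strings is represented by an object: take the sorted
list of its values and the labellings that sort them. An object over a subset
of $B$ becomes an object over $B$ if we record the size of the subset and
assign the remaining labels in all possible ways.

The next lemma belongs to the line of work of Miller~\cite{Miller} and
Schweitzer and Wiebking~\cite{SW}. We include a proof of the form we use.

\begin{lemma}\label{L:objects}
Fix $d$. Given a multiset $\cO$ of objects over $B$ and a labelling coset
$\Lambda$ of $B$ with group in $\Gamma_d$, we can compute invariantly, in
polynomial time, a subcoset of $\Lambda$ on which the image of $\cO$ is
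constant.
\end{lemma}
\begin{proof}
Identify $B$ with $[N]$ by a member of $\Lambda$, and let $\Delta$ be the group
of $\Lambda$. It suffices to canonise $\cO$ under $\Delta$.

For $P\subseteq[N]$, the \emph{$P$-shadow} of $(\tau,\Theta)$ consists of
$\tau$, the group of $\Theta$, and the set of restrictions to $P$ of members of
$\Theta$. This set is an orbit of that group and is encoded by its least
element. Let $\cO_P$ be the multiset of $P$-shadows. We solve the following
task recursively: given disjoint $\Delta$-invariant sets $P$ and $W$ such that
$\Delta$ fixes $\cO_P$, canonise $\cO_{P\cup W}$. The lemma is the case
$P=\emptyset$, $W=[N]$.

If $\Delta$ is intransitive on $W$, treat its orbits in the order of their
least elements. After each orbit, add it to $P$, move $\cO$ by an element of
the coset found, and replace $\Delta$ by the stabiliser of the result.

If $\Delta$ is transitive on $W$ and $|W|>1$, choose by a fixed rule a system
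of $m>1$ blocks on which $\Delta$ acts primitively. Let $\Delta_0$ be the
kernel of this action. For one $g$ in each coset of $\Delta_0$, canonise
$(g\cO)_{P\cup W}$ under $\Delta_0$. Keep the least result and unite the cosets
that attain it.

If $W=\{w\}$, let $\Omega$ be the set of all $(P\cup\{w\})$-shadows that extend
a member of $\cO_P$. Each member has at most $N$ extensions, and $\Delta$ acts
on the ordered set $\Omega$. The multiplicities in $\cO_{P\cup\{w\}}$ form a
string on $\Omega$, which we canonise by Theorem~\ref{T:BL}.

In the second case $\Delta_0$ has index at most $m^c$, and its orbits in $W$
have size at most $|W|/m$. By induction, the third case is reached at most
$|W|^{c+1}$ times.
\end{proof}

We say that a set is \emph{controlled} by some data if we can compute from the
data, invariantly and in polynomial time, a labelling coset of the set with
group in $\Gamma_d$. The constant $d$ is fixed in Section~\ref{S:resolved}.

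\begin{lemma}\label{L:control}
If $B$ is controlled, then so are the following, when they are computed
invariantly from the same data:
\begin{enumerate}
\item the set $B^j$, for fixed $j$;
\item any set of functions from $B$ to strings, and hence any subset or family
  of subsets of $B$;
\item the disjoint union of sets $C_b$, $b\in B$, each given with a labelling
  coset with group in $\Gamma_d$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), order tuples lexicographically. For (2), apply Lemma~\ref{L:objects}
to the functions. Each labelling in the resulting subcoset orders the functions
by their images. These orders form a coset whose group is a quotient of the
group of the subcoset.

For (3), apply Lemma~\ref{L:objects} to the function that sends $b$ to $|C_b|$
and the group of $C_b$. Order the sets $C_b$ by any member of the subcoset, and
each $C_b$ by any member of its own coset. The resulting labellings form a
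coset. Its group has the product of the groups of the $C_b$ as a normal
subgroup, with a quotient in $\Gamma_d$.
\end{proof}

We only apply these rules to sets of polynomial size, so we may use them
polynomially many times in succession.

\section{Templates}
\label{S:templates}

We now describe the source of hardness. A template subdivides the edges of a
bipartite graph and then flips pairs according to their positions along the
subdivided edges.

\begin{definition}
A \emph{template} $T$ consists of an integer $L\ge4$, a symmetric relation
$\varphi$ on $\{0,\dots,L\}$, with loops allowed, and a set
$I\subseteq\{0,L\}$. Let $J$ be a bipartite graph with sides $J_0$ and $J_L$,
and let $N\ge0$. The \emph{skeleton} $S(J,N)$ is built as follows.
\begin{itemize}
\item Give the vertices of $J_0$ position $0$ and those of $J_L$ position $L$.
  Replace each edge by a path with positions $0,1,\dots,L$.
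\item For each $i\in I$, turn the neighbourhood of every vertex of $J_i$ into a
  clique.
\item Add $N$ isolated vertices in each position.
\end{itemize}
The uncoloured graph $T(J,N)$ arises from the skeleton by flipping all pairs of
positions in $\varphi$. A class \emph{contains} $T$ if it contains all the
graphs $T(J,N)$.
\end{definition}

\begin{proposition}\label{P:hard}
If a class contains a template, then isomorphism of graphs in the class is
$\GI$-complete.
\end{proposition}
\begin{proof}
Isomorphism is $\GI$-complete for connected bipartite graphs $J$ of minimum
degree at least $3$ with $|J_0|<|J_L|$. To see this, add three universal
vertices to a given non-empty graph and take the incidence graph, with the
edges forming $J_L$. Then add to $J_0$ one vertex adjacent to all of $J_L$.
Isomorphisms between such graphs respect the sides.

Let $n$ be the order of $S(J,0)$, and map $J$ to $T(J,10n)$. Isomorphic graphs
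have isomorphic images, so it remains to recover $J$ from $T(J,10n)$. The order
of this graph determines $n$. Call two positions \emph{similar} if $\varphi$
relates them to the same positions. The neighbourhoods of two vertices differ
in at most $2n+2$ vertices if their positions are similar, and in at least
$10n-2$ vertices otherwise. So the graph determines the partition of its
vertices by similarity.

Each part has at least $10n$ vertices, while all degrees in the skeleton are
below $n$. Hence the majority adjacency between two parts, or within one part,
tells whether they were flipped. This recovers the skeleton. Deleting isolated
vertices, contracting the edges that lie in triangles and suppressing vertices
of degree $2$ now gives $J$.
\end{proof}

A first consequence of excluding templates is that neighbourhoods fall into few
clusters.

\begin{lemma}\label{L:vc}
Let $\cC$ be closed under induced subgraphs and contain no template. For every
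$\eta>0$ there is a $c$ with the following property. If $G\in\cC$ and $A,B$ are
non-empty vertex sets, then for some $a\in A$ at least $|A|/c$ vertices of $A$
have a neighbourhood in $B$ that differs from that of $a$ in at most $\eta|B|$
vertices.
\end{lemma}
\begin{proof}
Skeletons with $I=\emptyset$ are bipartite by parity of position. Flipping
nothing, everything, or all pairs of even positions gives templates consisting
of bipartite, co-bipartite or split graphs, respectively. So $\cC$ contains
none of these three classes entirely. For a class closed under induced
subgraphs, this implies that the neighbourhoods have bounded
VC-dimension~\cite{BLLPT}. By Haussler's packing lemma~\cite{Haussler}, a
family of traces of neighbourhoods on $B$ that pairwise differ in more than
$\eta|B|$ vertices has size at most some $c=c(\cC,\eta)$. Take a maximal such
family from $A$ and apply the pigeonhole principle.
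\end{proof}

\section{Resolved partitions}
\label{S:resolved}

From here until the end of Section~\ref{S:canon}, $\cC$ is a finitely defined
class containing no template. Let $r\ge3$ bound the order of its forbidden
induced subgraphs. Stability refers to this value of $r$. We put
\[
\eps=\frac{1}{100r^4\kappa^2},
\]
where $\kappa\ge1$ is the constant of Lemma~\ref{L:growth} below, which depends
only on $r$.

\begin{definition}
A partition of the vertices of $G$ is \emph{resolved} if it is stable, every
class is a singleton or has size at least $1/\eps$, and every pair of classes,
equal or not, has density at most $\eps$ or at least $1-\eps$. Its
\emph{residue} is the graph obtained from $G$ by flipping the pairs of density
at least $1-\eps$.
\end{definition}

In the residue all densities between classes are at most $\eps$. We want to
reach a resolved partition while keeping the set of classes controlled. The
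following lemma deals with intermediate densities.

\begin{lemma}\label{L:spectral}
There is an $m$, depending only on $\cC$, such that the following holds. Let
$A,B$ be classes of an equitable partition of $G\in\cC$ with
$\eps<\theta(A,B)<1-\eps$. From $(G,A,B)$ we can compute, invariantly and in
polynomial time, a partition of $A$ into at least two parts and a labelling
coset of the parts whose group embeds in the orthogonal group $O(m)$.
\end{lemma}
\begin{proof}
Write $\theta=\theta(A,B)$, and let $M$ be the $A\times B$ adjacency matrix
with $\theta$ subtracted from every entry. Let $\lambda$ be the largest
eigenvalue of $MM^{\top}$ and $W$ its eigenspace.

Apply Lemma~\ref{L:vc} with $\eta=\eps/4$ to obtain $a$ and $c$. Let $z$ be the
indicator vector of the neighbourhood of $a$ in $B$. At least $|A|/c$ entries
of $Mz$ are at least $(\theta-\eta-\theta^2)|B|\ge\eps|B|/4$. Since
$\|z\|^2\le|B|$, we get $\lambda\ge\eps^2|A||B|/(16c)$. The trace of
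$MM^{\top}$ is at most $|A||B|$, so
$\dim W\le m:=\lceil16c/\eps^2\rceil$.

Map each vertex of $A$ to the projection of its unit vector onto $W$, and let
$Q$ be the set of images. These vectors span $W$. The columns of $M$ sum to
zero, so $W$ is orthogonal to the constant vectors, and the projections of the
vertices sum to zero. Thus $|Q|\ge2$. The parts are the preimages of the
members of $Q$.

Each ordered basis of $W$ chosen from $Q$ gives a labelling of $Q$: sort $Q$ by
the tuples of inner products with the basis. Keep the labellings whose Gram
matrix is lexicographically least. They form a coset of the group of all
permutations of $Q$ that preserve inner products. This group embeds in $O(m)$,
as $Q$ spans $W$.

There are at most $|A|^m$ bases. All numbers lie in $\mathbb{Q}(\lambda)$,
where $\lambda$ is an eigenvalue of a rational matrix. Exact linear algebra and
comparison in this field take polynomial time, using polynomial
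factorisation~\cite{LLL}.
\end{proof}

By Jordan's theorem~\cite[Theorem 14.12]{Isaacs}, a finite subgroup of $O(m)$
has an abelian normal subgroup of index bounded in terms of $m$. We now fix $d$
so that $\Gamma_d$ contains these groups and all symmetric groups of degree
less than $1/\eps$.

\begin{proposition}\label{P:resolve}
Given $G\in\cC$ and an unordered partition $\cP$ of its vertices, we can
compute invariantly, in polynomial time, a resolved partition $\cP^*$ that
refines $\cP$. If $\cP$ is controlled, then so is $\cP^*$.
\end{proposition}
\begin{proof}
Alternate two steps until neither changes the partition. First, replace the
partition by the stable one that the Weisfeiler--Leman algorithm produces.
Second, split all classes of size less than $1/\eps$ into singletons, and split
each class $A$ by the partitions of Lemma~\ref{L:spectral} for all $B$ of
intermediate density at once. The process ends with a resolved partition after
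at most $|V(G)|$ repetitions. It does not depend on names for the classes.

For control we use Lemma~\ref{L:control}. An initial colour of $r$-tuples is
described by a function on $\cP^r$. If $C$ is the set of colours in one round,
a colour in the next round is described by a function on $C^{r+1}$, recording
the old colour and the multiset. So the colours of every round are controlled,
and so is the subset of final vertex colours.

In the second step, the small classes and the pairs $(A,B)$ of intermediate
density form controlled sets. By Lemma~\ref{L:control}(3),Lemma~\ref{L:spectral} and the choice of $d$, we also control the disjoint
union of the old classes, the singletons in small classes, and all the parts.
Each new class is determined by the members of this union that contain it, so
Lemma~\ref{L:control}(2) applies.
\end{proof}

\section{Canonical refinement of a connected residue}
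\label{S:residue}

Throughout this section $G\in\cC$ has at least two vertices, $\cP$ is a
resolved partition of $G$, and its residue $H$ is connected. \emph{Adjacency,
walks and densities refer to $H$}, and types refer to $\cP$. The aim is to find
a proper refinement of $\cP$ that appears whichever vertex we individualise.

For a class $F$, let $p(F)$ be the largest density between $F$ and any class.
Let $p\le\eps$ be the largest of the numbers $p(F)$. Some vertex has a
neighbour in $F$, so $1/|F|\le p(F)$. Therefore
\begin{equation}\label{E:touch}
\text{a uniform vertex of $F$ touches a given vertex with probability at most }
2p(F).
\end{equation}

\begin{definition}
A \emph{fan} is an induced subgraph of $H$ made of a \emph{centre} and $r$
disjoint paths of the same type, the \emph{legs}, each with $r+1$ vertices. The
centre is adjacent to the first vertex of each leg. The first vertices form a
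clique or an independent set, and there are no other edges outside the legs.
The \emph{profile} of the fan is the sequence of classes of the last $r$
vertices of a leg.
\end{definition}

The first lemma is the place where we use that $\cC$ is finitely defined.

\begin{lemma}\label{L:fans}
There is no induced path in $H$ with at least $2r$ vertices whose type, read
from each of its two ends, begins with the profile of a fan.
\end{lemma}
\begin{proof}
Suppose there is one. We define a template by assigning a class to each
position. Positions $0$ and $1$ get the classes of the centre and the first
vertices of one fan. Positions $2,\dots,L-2$ get the classes along the path.
Positions $L-1$ and $L$ get the classes of the first vertices and the centre of
the other fan. Let $I$ record which fans have a clique. Let $\varphi$ relate
two positions if their classes were flipped in forming $H$.

Take a set $X$ of at most $r$ vertices in a skeleton, and consider a component
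of the subgraph it induces. If the component has a vertex in position $0$ or
$1$, it lies in positions at most $r$, on at most $r$ paths at a single vertex
of $J_0$, or is a single vertex. It then embeds in the first fan. The same
holds at the other end. Any other component embeds in the induced path. So
every component has an induced embedding into $H$ that respects the classes.

Choose such embeddings uniformly and independently for all components. By (W1)
and~\eqref{E:touch}, vertices from different components touch with total
probability at most $r^2\eps<1$. So the whole subgraph induced by $X$ has an
induced embedding into $H$ that respects the classes. Undoing the flips shows
that $T(J,N)[X]$ is isomorphic to an induced subgraph of $G$. Hence $T(J,N)$
has no forbidden induced subgraph. Thus $\cC$ contains a template, a
contradiction.
\end{proof}

Next we show that short walks reach little more than single edges can.

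\begin{lemma}\label{L:growth}
There is a $\kappa\ge1$, depending only on $r$, such that for every type
$(F_0,\dots,F_j)$ with $j\le r+6$, the walks of this type from a given vertex
have at most $\kappa p|F_j|$ different ends.
\end{lemma}
\begin{proof}
By (W2), the fraction of the last class reached by walks of a given type does
not depend on the start. Let $q_j$ be the largest such fraction over all types
of length at most $j$. Then $q_1=p$. Put $s=2r+2$, and let $t$ be such that
every graph on $t$ vertices has a clique or an independent set of size $r$. Let
\[
D=2^{st+1}\bigl(1+st(r+6)\bigr)^2 .
\]
We show that $q_j\le Dq_{j-1}$ for $2\le j\le r+6$, so that $\kappa=D^{r+5}$
will do.

Suppose $q:=q_j>Dq_{j-1}$, and let $(F_0,\dots,F_j)$ attain $q$. Let $R$ be the
set of pairs joined by a walk of this type. A \emph{link} is a random walk
chosen as in (W3), and its two ends are \emph{hubs}. Given either hub, the
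other is uniform on a fraction $q$ of its class.

We glue links along a tree, always identifying an $F_0$-end with an $F_0$-end
or an $F_j$-end with an $F_j$-end. Start from a uniform hub, and draw each
further link conditionally on the hub at which it is attached. Both ends of a
link are uniform, so the distribution does not depend on the starting hub.
Consider two different places $u,w$ in this tree of links that are not
consecutive. They \emph{conflict} if they touch in $H$, with one exception: two
neighbours of a common hub may be adjacent. We claim that they conflict with
probability at most $2/D$.

\emph{Case 1: the route from $u$ to $w$ in the tree contains a whole link.}
Condition on everything on the side of $u$, up to the near hub of this link.
The law of the far hub is at most $1/q$ times the uniform law. Passing from a
hub to a vertex of a link at that hub preserves uniform laws. So the law of $w$
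is also at most $1/q$ times uniform, and~\eqref{E:touch} gives the bound
$2p/q\le2/D$.

\emph{Case 2: $u$ and $w$ are inner vertices of different links at a common
hub.} Say $w$ is at least as far from the hub as $u$. A conflict means that
$u=w$, or that they are adjacent and $w$ is at least two steps from the hub. In
each event, the far end of the link of $w$ is reached from $u$ by a walk of a
fixed type and of length at most $j-1$. Conditionally on the link of $u$, each
event has probability at most $q_{j-1}/q\le1/D$.

\emph{Case 3: $u$ and $w$ lie on the same link.} If they are equal, or if they
are adjacent, then the hubs of the link are joined by a walk of a fixed type
and of length at most $j-1$. Again each event has probability at most $1/D$.
This proves the claim.

A \emph{chain} is a sequence of $s$ links, traversed alternately forwards and
backwards. Its \emph{shape} is the set of inner hubs whose two neighbours on
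the chain are adjacent. If a chain has no conflict, deleting these hubs leaves
an induced path. This path has at least $s+2$ vertices, and its type depends
only on the shape. Fix a shape $\sigma$ of probability at least $2^{-s}$.

Draw $t$ chains independently from a common uniform first hub. By Jensen's
inequality, they all have shape $\sigma$ with probability at least $2^{-st}$.
By the claim and the choice of $D$, the probability of any conflict is smaller
than this. So there are $t$ such chains without conflicts. Among them are $r$
whose vertices next to the common hub form a clique or an independent set. The
initial parts of their induced paths form a fan. The same argument with a
common last hub gives a fan at the other end. Now take the induced path of one
conflict-free chain of shape $\sigma$, and remove two vertices from each end.
What remains contradicts Lemma~\ref{L:fans}.
\end{proof}

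Now let $\cY$ be a resolved partition of $G$ that refines $\cP$ and has a
singleton class. We call its classes \emph{cells}, to tell them from the
classes of $\cP$. The partition $\cY$ is equitable in $H$. Every pair of cells
is either \emph{sparse}, with density at most $\eps$ in $H$, or \emph{dense},
with density at least $1-2\eps$. The extra $\eps$ allows for the diagonal when
a cell is flipped with itself.

A vertex is \emph{anchored} if its cell belongs to a dense pair. The vertex of
a singleton cell has a neighbour, so it is anchored. If a cell $Y$ is dense to
$Y'$, then any two vertices of $Y$ have a common neighbour in $Y'$. Hence
\begin{equation}\label{E:anchor}
\begin{gathered}
\text{from an anchored vertex, walks of one type and of length $2$}\\
\text{reach its whole cell.}
\end{gathered}
\end{equation}

\begin{lemma}\label{L:anchored}
If $A$ is a class with $p(A)=p$, then every vertex of $A$ is anchored.
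\end{lemma}
\begin{proof}
Suppose that $a\in A$ is not. Let $x_0,\dots,x_L=a$ be a shortest path from the
set of anchored vertices to $a$. Let $Y_i$ be the cell of $x_i$ and $F_i$ its
class. Only $x_0$ is anchored, so all pairs involving one of $Y_1,\dots,Y_L$
are sparse. Distance to the anchored set is constant on cells, because $\cY$ is
equitable. So the cells $Y_i$ are distinct, and non-consecutive ones have no
edges between them.

\emph{Step 1: $p(F_i)\le\eps\kappa p$ for $1\le i\le\min(L,r+3)$.} Let $F$ be
any class, and let $U$ be the union of the cells in $F$ that have an edge to
$Y_i$. By equitability, every vertex of $U$ has a neighbour in $Y_i$, every
vertex of $Y_i$ has one in $Y_{i-1}$, and so on. With~\eqref{E:anchor}, all of
$U$ is reached from $x_0$ by walks of one type and of length $i+3$.
Lemma~\ref{L:growth} gives $|U|\le\kappa p|F|$. The vertex $x_i$ is adjacent to
at most a fraction $\eps$ of each cell. So it has at most $\eps\kappa p|F|$
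neighbours in $F$, as required. Since $p(F_L)=p$ and $\eps\kappa<1$, it follows
that $L>r+3$.

\emph{Step 2: there is a fan with profile $(F_1,\dots,F_r)$.} Let $Y'$ be dense
to $Y_0$, and choose a uniform centre in $Y'$. Independently choose $r$ legs.
Each starts at a uniform vertex of $Y_0$ and moves to uniform neighbours in
$Y_1,\dots,Y_r$ in turn. Each leg is an induced path, and its vertices are
uniform in their cells. Each of $Y_0,\dots,Y_r$ lies in a sparse pair with an
edge, and so has at least $1/\eps$ vertices.

Require the first vertices to form a clique if $Y_0$ is dense to itself, and an
independent set otherwise. Any two chosen vertices not on the same leg are then
distinct and have the adjacency required of a fan, except with probability at
most $3\eps$. There are $r^2+r+1$ vertices, so by the choice of $\eps$ some
outcome is a fan.

\emph{Step 3: two copies of the path meet.} Apply (W3) to the type
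$(F_1,\dots,F_L)$ and the pairs at distance $L-1$ that are joined by a walk of
this type. There is such a pair, namely $(x_1,x_L)$. Draw two independent
shortest paths $y_1,\dots,y_L$ and $z_1,\dots,z_L$ in this way.

The ends $y_L,z_L$ are independent and uniform in $A$. Some vertex adjacent to
$y_L$ has $p|A|$ neighbours in $A$, so the ends have a common neighbour with
probability at least $p$. By Step~1 and~\eqref{E:touch}, the probability that
$y_i$ touches $z_{i'}$ for some $i,i'\le r+3$ is at most
$2(r+3)^2\eps\kappa p<p$. So we can fix two paths whose ends have a common
neighbour $b$, and for which no such touching occurs.

Both paths are shortest paths, and their ends are at distance at most $2$. So
$y_i$ can touch $z_{i'}$ only if $|i-i'|\le3$. It follows that $y_1,\dots,y_r$
touch no vertex of the second path. They do not touch $b$ either, as their
distance to $y_L$ exceeds $3$. The same holds for $z_1,\dots,z_r$ and the first
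path. Take a shortest path from $y_1$ to $z_1$ in the subgraph induced by the
two paths and $b$. It begins with $y_1,\dots,y_r$ and ends with
$z_r,\dots,z_1$. By Step~2, this contradicts Lemma~\ref{L:fans}.
\end{proof}

It remains to turn this into an exact statement that does not depend on $\cY$.

\begin{theorem}\label{T:root}
There is a real function on $V(G)$ that is not constant on some class of $\cP$,
but is constant on the cells of every resolved partition $\cY$ that refines
$\cP$ and has a singleton cell.
\end{theorem}
\begin{proof}
Let $A,B$ be classes of density $p$. Let $M$ be the $A\times B$ adjacency
matrix of $H$, and put $\sigma^2=p^2|A||B|$. The constant vectors are
eigenvectors of $MM^{\top}$ with eigenvalue $\sigma^2$.

Let $x$ be the indicator vector of the neighbourhood in $A$ of some $b\in B$,
so that $\|x\|^2=p|A|$. The entries of $M^{\top}x$ sum to $p^2|A||B|$. By
Lemma~\ref{L:growth}, at most $\kappa p|B|$ of them are non-zero. The
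Cauchy--Schwarz inequality gives
\[
\|M^{\top}x\|^2\ge\sigma^2\|x\|^2/\kappa .
\]
The constant component of $x$ contributes only $p\sigma^2\|x\|^2$ to the left
side. Hence $MM^{\top}$ has a non-zero eigenvector $f$, orthogonal to the
constants, with eigenvalue at least $(1/\kappa-\eps)\sigma^2$. Extend $f$ by
zero outside $A$. It is not constant on $A$, and it was chosen without
reference to $\cY$.

Now let $\cY$ be given. Let $\Pi_A$ and $\Pi_B$ be the orthogonal projections
that average over the cells in $A$ and in $B$. Equitability gives
$\Pi_AM=M\Pi_B$. This matrix $\bar M$ is $M$ with each block replaced by its
density. In particular $\Pi_A$ commutes with $MM^{\top}$.

Consider a block $Y\times Y'$ of density $\theta$. There, a row of $M-\bar M$
has absolute sum $2\theta(1-\theta)|Y'|$. This is at most $4\eps|Y'|$, and is
zero if the block has no edge. Every vertex of $A$ is anchored, by
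Lemma~\ref{L:anchored}. So by~\eqref{E:anchor} and Lemma~\ref{L:growth}, the
cells in $B$ with an edge to $Y$ have total size at most $\kappa p|B|$. The
absolute row sums of $M-\bar M$ are therefore at most $4\eps\kappa p|B|$.
Likewise the absolute column sums are at most $4\eps\kappa p|A|$. The operator
norm is at most the geometric mean of these two bounds, so
$\|M-\bar M\|\le4\eps\kappa\sigma$.

Put $g=f-\Pi_Af$. It lies in the same eigenspace as $f$, and
$\bar M^{\top}g=0$. Thus
\[
(1/\kappa-\eps)\sigma^2\|g\|^2\le\|M^{\top}g\|^2
=\|(M-\bar M)^{\top}g\|^2\le16\eps^2\kappa^2\sigma^2\|g\|^2 .
\]
Our choice of $\eps$ gives $1/\kappa-\eps>16\eps^2\kappa^2$. So $g=0$, which
says that $f$ is constant on cells.
\end{proof}

\section{Canonisation in classes without a template}
\label{S:canon}

We now build an invariant tree from a coloured graph $G\in\cC$ and canonise $G$
along it. The colours of $G$ play no part in building the tree.

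A node is a pair $(K,\cP)$, where $\cP$ is a partition of $K\subseteq V(G)$.
The root is $(V(G),\{V(G)\})$, and nodes with $|K|=1$ are leaves. At any other
node, let $\cP^*$ be given by Proposition~\ref{P:resolve} for $G[K]$, and let
$H$ be its residue. We define a partition $\cQ$ of $K$ and the children of the
node.
\begin{itemize}
\item If $H$ is disconnected, let $\cQ=\cP^*$. There is one child for each
  component of $H$, carrying the restriction of $\cQ$.
\item If $H$ is connected, then for each $v\in K$ split $\{v\}$ off its class
  in $\cP^*$ and apply Proposition~\ref{P:resolve} to obtain $\cY_v$. Let $\cQ$
  be the finest partition that all the $\cY_v$ refine. The only child is
  $(K,\cQ)$.
\end{itemize}
In the second case $\cQ$ is strictly finer than $\cP^*$, by
Theorem~\ref{T:root}. So each step down the tree either shrinks $K$, or keeps
$K$ and refines the partition properly. The tree therefore has polynomial size
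and is computed invariantly in polynomial time.

In both cases $\cQ$ refines $\cP$. There is also a symmetric relation $\varphi$
on $\cQ$ such that vertices in different children are adjacent in $G$ exactly
when their classes are related. In the first case it consists of the flipped
pairs, and in the second we take it to be empty.

One vertex suffices to control all the partitions along its branch.

\begin{lemma}\label{L:branch}
At every inner node $(K,\cP)$, and for every $v\in K$, the partitions $\cP$ and
$\cQ$ are controlled by $G$, the node and $v$.
\end{lemma}
\begin{proof}
Descend along the nodes that contain $v$. At the root $\cP$ has one class. If
$\cP$ is controlled, so is $\cP^*$, by Proposition~\ref{P:resolve}.

If the residue is disconnected, the partition of the child containing $v$
corresponds to a subset of $\cQ=\cP^*$, and Lemma~\ref{L:control}(2) applies.
If it is connected, splitting off $\{v\}$ preserves control, by
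Lemma~\ref{L:control}(3). So $\cY_v$ is controlled. The classes of $\cQ$ are
unions of cells of $\cY_v$, and Lemma~\ref{L:control}(2) applies again.
\end{proof}

We can now prove the dichotomy.

\begin{theorem}\label{T:main}
Let $\cC$ be a class defined by finitely many forbidden induced subgraphs. If
$\cC$ contains a template, then isomorphism of graphs in $\cC$ is
$\GI$-complete. Otherwise coloured graphs in $\cC$ have a canonical form
computable in polynomial time.
\end{theorem}
\begin{proof}
The first statement is Proposition~\ref{P:hard}. For the second, we work up the
tree and compute invariantly, for each node $(K,\cP)$, an object
$(\tau,\Theta)$ over $\cP$. Here $\tau$ encodes a coloured graph on $[|K|]$
whose vertices also carry \emph{marks} from $[|\cP|]$. We maintain the
following property.
\begin{itemize}
\item[$(*)$] For every $\lambda\in\Theta$ there is a colour-preserving
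  isomorphism from $G[K]$ to $\tau$ that maps each $P\in\cP$ onto the vertices
  marked $\lambda(P)$.
\end{itemize}
At a leaf, $\tau$ is a single vertex with its colour.

At an inner node, form a multiset $\cO$ of objects over $\cQ$, each tagged with
its kind. It consists of the objects of the children, the sets $\{Q,Q'\}$ with
$(Q,Q')\in\varphi$, and the sets $\{Q\in\cQ: Q\subseteq P\}$ for $P\in\cP$. For
each $v\in K$, apply Lemma~\ref{L:objects} to $\cO$ and the coset from
Lemma~\ref{L:branch}. This gives a labelling coset $\Lambda_v$ of $\cQ$ on
which the image of $\cO$ is constant.

From this image alone we assemble a graph $\tau_v$. List the images of the
children's objects in order, and take disjoint copies of their graphs. In each
copy, apply to the marks the inverse of the least member of the image coset, so
that the marks become labels of $\cQ$. Join vertices in different copies as the
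image of $\varphi$ prescribes. Finally, rank the classes of $\cP$ by the least
label of a class of $\cQ$ inside them, and replace each mark by the rank of the
class of $\cP$ it belongs to.

Let $\mu\in\Lambda_v$. If a child has coset $\Theta'$, the least member of its
image coset is $\lambda'\mu^{-1}$ for some $\lambda'\in\Theta'$. So $(*)$ for
the child gives an isomorphism onto its copy that takes each $Q$ to the
vertices with the intermediate mark $\mu(Q)$. Together these maps form an
isomorphism from $G[K]$ to $\tau_v$. Hence the ranking of $\cP$ induced by
$\mu$ satisfies $(*)$ for $\tau_v$.

Let $\tau$ be the least of the graphs $\tau_v$. Let $\Theta$ be the smallest
labelling coset containing the rankings induced by $\Lambda_v$ for all $v$ with
$\tau_v=\tau$. It is computed from generators of these cosets. The set of all
labellings of $\cP$ that satisfy $(*)$ for $\tau$ is itself a coset, so it
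contains $\Theta$. This establishes $(*)$.

All steps are invariant, and each node requires at most $|V(G)|$ applications
of Lemma~\ref{L:objects} to inputs of polynomial size. At the root, $\tau$
without its marks is a canonical form of $G$.
\end{proof}

\section{Canonisation parameterized by elimination distance}
\label{S:elim}

The \emph{elimination distance} of $G$ to $\cC$ is $0$ if $G\in\cC$. Otherwise,
if $G$ is connected, it is one more than the least elimination distance of a
graph obtained by deleting one vertex. If $G$ is disconnected, it is the
maximum over the components~\cite{BD}.

We treat a more general parameter, due to Eiben et al.~\cite{EGHK}. The
\emph{torso} of $X\subseteq V(G)$ is obtained from $G[X]$ by making $N(Z)$ a
clique for every component $Z$ of $G\setminus X$. The graph $G$ has
\emph{$\cC$-treewidth} at most $k$ if, for some $X$, all these components lie
in $\cC$ and the torso has treewidth at most $k$. The vertices deleted in $k$
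rounds of elimination form such a set, since their torso has tree-depth at most
$k$. So $\cC$-treewidth is at most elimination distance.

Call $U\subseteq V(G)$ \emph{$k$-secluded} if $G[U]$ is a connected graph in
$\cC$ and $|N(U)|\le k$. We use the following result of Jansen, de Kroon and
W{\l}odarczyk. They prove it for seclusion-maximal sets, which include the
inclusion-maximal ones.

\begin{theorem}[\cite{JKW}]\label{T:secluded}
Let $\cC$ be a fixed finitely defined class. Every vertex of an $n$-vertex
graph lies in at most $2^{O(k)}$ inclusion-maximal $k$-secluded sets, and these
can be listed in time $2^{O(k)}n^{O(1)}$.
\end{theorem}

This lets us replace an arbitrary witness $X$ by an invariant one.

\begin{lemma}\label{L:torso}
Let $\cC$ be finitely defined. From $G$ and $k$ we can compute invariantly, in
$\FPT$ time, a set $X^*$ such that all components of $G\setminus X^*$ lie in
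$\cC$. If $G$ has $\cC$-treewidth at most $k$, then the torso of $X^*$ has
treewidth at most $g(k)$, for a computable function $g$.
\end{lemma}
\begin{proof}
Say \emph{secluded} for $(k+1)$-secluded, and let $s$ be the bound of
Theorem~\ref{T:secluded} for $k+1$. Let $X^*$ consist of the vertices in no
secluded set, together with $N(U)$ for every maximal secluded set $U$. Each
component of $G\setminus X^*$ lies inside a maximal secluded set, and so
belongs to $\cC$.

We claim that any secluded set $U_0$ contains at most $(k+1)^2s$ vertices of
$X^*$. Such a vertex lies in $N(U)$ for a maximal secluded set $U$. Then
$U\not\subseteq U_0$, since otherwise $U=U_0$. As $U$ is connected and has a
neighbour in $U_0$, it meets $N(U_0)$. There are at most $(k+1)s$ maximal
secluded sets meeting $N(U_0)$, and each has at most $k+1$ neighbours. This
proves the claim. With $m=k+1+(k+1)^2s$, it follows that $|N(Z)|\le m$ for
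every component $Z$ of $G\setminus X^*$.

Let $X$ witness that $G$ has $\cC$-treewidth at most $k$, and take a tree
decomposition of its torso of width at most $k$. For each component $U_0$ of
$G\setminus X$, the clique $N(U_0)$ lies in a bag, so $U_0$ is secluded. Attach
there a new bag $N(U_0)\cup(X^*\cap U_0)$. This gives a decomposition of the
torso of $X\cup X^*$ with bags of size at most $m$.

Now replace each $x\in X\setminus X^*$, in every bag, by $N(Z)$, where $Z$ is
the component of $G\setminus X^*$ containing $x$. For $u\in N(Z)$, the set
$(Z\cap X)\cup\{u\}$ is connected in the torso of $X\cup X^*$. So the bags
containing $u$ still form a subtree. Every set $N(Z)$ now lies in a bag: this
is clear if $Z$ meets $X$, and otherwise $N(Z)$ was already a clique. We have
obtained a tree decomposition of the torso of $X^*$ with bags of size at most
$m^2$.
\end{proof}

\begin{theorem}\label{T:fpt}
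Let $\cC$ be a finitely defined class containing no template. Then graph
canonisation is $\FPT$ parameterized by $\cC$-treewidth, and hence by
elimination distance to $\cC$.
\end{theorem}
\begin{proof}
Find the least $k$ for which the set $X^*$ of Lemma~\ref{L:torso} has a torso
of treewidth at most $g(k)$. This test is $\FPT$, the choice is invariant, and
$k$ is at most the $\cC$-treewidth of $G$. Each component $Z$ of
$G\setminus X^*$ has at most $g(k)+1$ neighbours.

For every ordering $\sigma$ of $N(Z)$, extend the colour of each vertex of $Z$
by the set of positions in $\sigma$ of its neighbours. Let $c(Z,\sigma)$ be the
canonical form of this coloured graph, given by Theorem~\ref{T:main}. Build a
coloured graph $G'$ from $G[X^*]$ as follows, using fresh colours. For each
$(Z,\sigma)$ add a vertex coloured $c(Z,\sigma)$. Join it to the $i$-th vertex
of $\sigma$ through a new vertex coloured $i$, for every $i$.

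The graph $G'$ is computed invariantly in $\FPT$ time and has treewidth at most
$g(k)+2$. Lokshtanov et al.~\cite{LPPS17} canonise graphs in $\FPT$ time
parameterized by treewidth. Colours are handled by attaching to each vertex a
cycle whose length codes the rank of its colour. So we obtain a canonical form
of $G'$.

This form contains an ordered copy of $G[X^*]$. For each $Z$ it contains
exactly one added vertex whose ordering $\sigma$ is increasing. Discard the
other added vertices and their paths. Replace each remaining one, with its
paths, by the graph $c(Z,\sigma)$, attached as its colours prescribe. The
result is isomorphic to $G$ and depends only on the canonical form of $G'$.
\end{proof}

\begin{corollary}
For every class $\cC$ defined by finitely many forbidden induced subgraphs,
either isomorphism of graphs in $\cC$ is $\GI$-complete, or graph isomorphism
is $\FPT$ parameterized by elimination distance to $\cC$.
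\end{corollary}

\begin{remark}
A class of bounded degree contains no template, since $T(J,N)$ has a vertex of
large degree when $J$ is a large star and $N$ is large. So
Theorem~\ref{T:fpt} includes the main theorem of~\cite{BD}.
\end{remark}

\section{Conclusion}

Among finitely defined classes, templates are the only source of
$\GI$-hardness, unless $\GI$ itself is tractable. Every finitely defined class
without a template has a polynomial-time canonical form, and can serve as the
trivial class for elimination distance.

We have not shown how to decide, from the list of forbidden subgraphs, whether
a class contains a template. A given template can be checked in finite time,
but we have no computable bound on the length $L$ that must be considered. The
six pairs left open in~\cite{Bonamy} are natural test cases.

Two wider questions remain. The first is whether Theorem~\ref{T:fpt} holds for
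every class that is closed under induced subgraphs and has polynomial-time
canonisation. The second is whether the dichotomy extends to directed graphs.
There Lemma~\ref{L:vc} has no analogue, as tournaments show, and a dichotomy
would have to classify tournament isomorphism.

\end{document}
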